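\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Mbf}{\mathbf M}
\newcommand{\Nbf}{\mathbf N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\dpr}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

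\title[Metric currents of arbitrary dimension]{Metric currents of arbitrary dimension:\\ products of one-dimensional currents, connectedness\\ and a corrected flat chain conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the metric currents of Euclidean space in every dimension and codimension. A $k$-current $\tau\mu$ of finite mass in $\R^d$ is a metric current if and only if its one-dimensional contractions are flat chains, that is, if and only if $\tau$ lies in the $k$-th exterior power of the decomposability bundle of $\mu$. This replaces the flat chain conjecture, which was recently disproved for $2\le k<d$. The main step is that exterior products of metric $1$-currents in a Hilbert space satisfy the joint continuity axiom. We show that this fails in $\ell^q$ for every $q>2$. We also extend to every dimension, with products of normal $1$-currents in place of normal currents, the theorem of Arroyo-Rabasa and Bouchitt\'e relating approximation in mass to curve rectifiability. The continuity follows from a lower semicontinuity theorem for quasiconvex integrals with respect to an arbitrary finite measure.

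\medskip
\noindent\textsc{Keywords:} decomposability bundle, derivation, flat chain conjecture, Jacobian, metric current, quasiconvexity.

\medskip
\noindent\textsc{MSC (2020):} 49Q15 (primary), 49J45, 51F30, 28A75 (secondary).
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A metric $k$-current in the sense of Ambrosio and Kirchheim \cite{AK} is a multilinear functional $T(f,\pi_1,\dots,\pi_k)$ of Lipschitz functions, which plays the role of the integral of $f\,d\pi_1\wedge\dots\wedge d\pi_k$ over a generalized surface. It is required to be local, to have finite mass, and to be continuous \emph{jointly} in $\pi_1,\dots,\pi_k$ under pointwise convergence with bounded Lipschitz constants. For Lebesgue measure, the last axiom is the weak continuity of Jacobian determinants, which one proves by integrating by parts. For a singular measure this argument is unavailable, and the axiom is hard to check.

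In $\R^d$, every metric $k$-current induces a classical current $\tau\mu$, where $\mu$ is a finite measure and $\tau$ is a $\mu$-integrable $k$-vector field. This paper determines which pairs $(\tau,\mu)$ occur.

\subsection{The flat chain conjecture and its failure}
The answer proposed in \cite[\S11]{AK} was the class of flat chains of finite mass. Equivalently, normal currents should be dense in mass among metric currents. This \emph{flat chain conjecture} holds for $k=1$, by Schioppa \cite{Sch}, and for $k=d$, by De Philippis and Rindler \cite{DR}. The one-dimensional statement was extended to complete quasiconvex spaces by Bate, Caputo, Tak\'a\v c, Valentine and Wald \cite{BCTVW}. Independently, Arroyo-Rabasa and Bouchitt\'e identified all the spaces in which it holds. They call a space \emph{curve rectifiable} if each of its $1$-rectifiable subsets is covered, up to an $\mathcal H^1$-null set, by countably many Lipschitz curves.

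\begin{theorem}[{\cite[Theorem A]{AB}}]\label{thm:AB}
A complete separable metric space $X$ is curve rectifiable if and only if normal $1$-currents are dense in mass among the metric $1$-currents of $X$.
\end{theorem}

The literal analogue of this theorem in higher dimensions is false. Indeed, Alberti, Bellettini, Marchese and Tak\'a\v c \cite{ABMT} have constructed non-flat metric $k$-currents in $\R^d$ for all $2\le k<d$. Their result leaves open what the metric currents of $\R^d$ are.

A necessary condition is known. Alberti, Bate and Marchese \cite{ABM} proved that $\tau$ must be tangent to the decomposability bundle $V(\mu,\cdot)$ of Alberti and Marchese \cite{AM16}. They also showed that tangency gives continuity in each $\pi_i$ \emph{separately}. The missing step is the passage from separate to joint continuity. In general metric spaces this step fails, as Williams \cite{Wil} showed in the Heisenberg group.

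\subsection*{Main contributions}

\subsection*{a) A characterization of Euclidean metric currents}
We prove that the necessary condition is sufficient for all $k$ and $d$ (Theorem~\ref{thm:euclid}). Thus flatness does characterize metric currents, provided it is imposed on the one-dimensional contractions of the current.

\subsection*{b) Products of one-dimensional currents}
In any space covered by countably many bi-Lipschitz copies of subsets of Hilbert space, the exterior product of metric $1$-currents is a metric current (Theorem~\ref{thm:product}). Hilbert space cannot be replaced by $\ell^q$ for any $q>2$.

\subsection*{c) Curve rectifiability in every dimension}
Theorem~\ref{thm:AB} extends to all $k$ once normal $k$-currents are replaced by sums of products of normal $1$-currents (Theorem~\ref{thm:density}). The extension involves a finite rank condition. This condition is automatic when $k=1$ and in subsets of $\R^d$, and it cannot be removed in general.

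\subsection*{d) Lower semicontinuity for arbitrary measures}
The analytic core of the paper is Theorem~\ref{thm:lsc}: Morrey's lower semicontinuity theorem holds for any finite measure on a Hilbert space and any derivations of that measure. No doubling, rectifiability or commutation hypothesis is needed.

\subsection*{A note on related work}
The description of currents by multivector fields of derivations, and the name \emph{precurrent}, come from \cite{Wil,Sch}. Our Lemma~\ref{lem:rank} is a version of that description. In \cite{ABMT}, joint continuity is proved for one particular current, by an almost-orthogonality argument adapted to its construction. Square summability across scales is decisive both there and here. Bouafia and De Pauw \cite{BD} characterize flat chains and metric currents in $\R^d$ by tensor norms on Lipschitz-free spaces, whereas our criterion is pointwise. Lower semicontinuity with respect to a measure has been studied under a notion of quasiconvexity that depends on the measure \cite{Fra}; we use the classical notion.

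Our proof starts from the completion of $1$-currents to cycles found in \cite{AB,BCTVW}. The energy inequality in Lemma~\ref{lem:linear} is a variant of Ball's computation of the Markov type of Hilbert space \cite{Ball}, and it serves as a substitute for Dorronsoro's estimate \cite{Dor}. The exponent in Example~\ref{ex:lq} is suggested by the vertical versus horizontal inequality of Lafforgue and Naor \cite{LN}.

\section{Definitions and description of the main results}

Throughout, $X$ is a complete separable metric space, and measures are finite and Borel.

\subsection*{Fundamental definitions}
A multilinear functional $T$ on $\Lip_b(X)\times\Lip(X)^k$ has \emph{finite mass} if
\[
|T(f,\pi_1,\dots,\pi_k)|\le\prod_{i=1}^k\Lip(\pi_i)\int|f|\,d\mu
\]
for some measure $\mu$. The least such measure is denoted by $\|T\|$, and $\Mbf(T):=\|T\|(X)$. Such a functional extends to $f\in L^1(\|T\|)$, which defines the restrictions $T\mres g$ and $T\mres E$. It is \emph{local} if it vanishes whenever some $\pi_i$ is constant on a neighborhood of $\{f\ne0\}$. We write $\pi^m\overset*\rightharpoonup\pi$ for pointwise convergence with bounded Lipschitz constants.

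\begin{definition}[Currents and precurrents]
Let $T$ be local and of finite mass. It is a \emph{metric $k$-current}, written $T\in\Mbf_k(X)$, if
\[
T(f,\pi_1^m,\dots,\pi_k^m)\to T(f,\pi_1,\dots,\pi_k)\qquad\text{whenever $\pi_i^m\overset*\rightharpoonup\pi_i$ for all $i$.}
\]
It is a \emph{$k$-precurrent} if it is alternating in $\pi_1,\dots,\pi_k$ and this continuity holds in each $\pi_i$ when the others are fixed.
\end{definition}

Metric currents are precurrents \cite[Theorem 3.5]{AK}, and both classes are closed under convergence in mass. A current $S\in\Mbf_1(X)$ is \emph{normal} if $\partial S:=S(1,\cdot)$ is a finite measure, and it is a \emph{cycle} if $\partial S=0$.

If $S\in\Mbf_1(X)$ and $\|S\|\le C\mu$, the identity $S(f,\pi)=\int f\,D\pi\,d\mu$ defines a linear map $D:\Lip(X)\to L^\infty(\mu)$. We call it the \emph{derivation} of $S$ relative to $\mu$.

\begin{definition}[Products]\label{def:product}
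Let $S_1,\dots,S_k\in\Mbf_1(X)$. Let $\mu$ be a measure concentrated on a Borel set $E$ with $\|S_i\|\mres E\le C\mu$, and let $D_i$ be the derivation of $S_i\mres E$. For $\theta\in L^1(\mu)$, the precurrent
\[
(f,\pi_1,\dots,\pi_k)\longmapsto\int f\,\theta\,\det(D_i\pi_j)\,d\mu
\]
is called a \emph{product} of $S_1,\dots,S_k$.
\end{definition}

The \emph{contractions} of a $k$-precurrent $T$ are the metric $1$-currents $(f,\pi)\mapsto T(f,\pi,\pi_2,\dots,\pi_k)$. We identify them with their derivations relative to $\|T\|$.

\begin{definition}[Finite rank]
A precurrent $T$ has \emph{finite rank} if $X$ is a countable union of Borel sets $E$ with the following property. For some $r=r(E)$, we have $\det(D_i\pi_j)_{i,j=1}^{r+1}=0$ $\|T\|$-a.e.\ on $E$, for all contractions $D_i$ of $T$ and all $\pi_j\in\Lip(X)$.
\end{definition}

Every $1$-current has finite rank, with $r=1$.

\begin{definition}
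The space $X$ is \emph{piecewise Hilbertian} if it is a countable union of Borel sets, each admitting a bi-Lipschitz embedding into $\ell^2$. It is \emph{piecewise Euclidean} if each of these sets admits a bi-Lipschitz embedding into some $\R^d$.
\end{definition}

\subsection{The metric currents of Euclidean space}
We say that $\tau\mu$ is \emph{induced} by $T\in\Mbf_k(\R^d)$ if $T(f,\pi_1,\dots,\pi_k)=\int f\dpr{\tau,d\pi_1\wedge\dots\wedge d\pi_k}\,d\mu$ for all smooth Lipschitz $\pi_i$. This identity determines $T$. The decomposability bundle $V(\mu,\cdot)$ is a Borel field of subspaces of $\R^d$. We use only the following property, which combines \cite[Theorem 1.2]{AM23} with the one-dimensional flat chain conjecture: for $v\in L^1(\mu;\R^d)$,
\begin{equation}\label{eq:one}
v\mu\text{ is induced by a metric current}\iff v\mu\text{ is a flat chain}\iff v(x)\in V(\mu,x)\ \ \mu\text{-a.e.}
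\end{equation}

\begin{thmx}\label{thm:euclid}
Let $1\le k\le d$, let $\mu$ be a measure on $\R^d$, and let $\tau\in L^1(\mu;\Lambda_k\R^d)$. The following are equivalent:
\begin{enumerate}
\item $\tau\mu$ is induced by a metric $k$-current;
\item $(\tau\mres dx_I)\,\mu$ is a flat $1$-chain for every multi-index $I$ of length $k-1$;
\item $\tau(x)\in\Lambda_kV(\mu,x)$ for $\mu$-a.e.\ $x$.
\end{enumerate}
\end{thmx}

The new implication is (3)$\Rightarrow$(1). It shows in particular that every measure with $\dim V(\mu,x)\ge k$ almost everywhere is equivalent to the mass of a metric $k$-current.

\begin{remark}
Flat $k$-chains are characterized in \cite{AM23} by the condition $\tau\in V_k(\mu,\cdot)$, for a certain bundle $V_k$ of $k$-vectors. By Theorem~\ref{thm:euclid}, the flat chain conjecture fails exactly for those measures for which $V_k(\mu,\cdot)\neq\Lambda_kV(\mu,\cdot)$ on a set of positive measure. The theorem also gives the continuity axiom for the current of \cite{ABMT} directly from its tangency to the decomposability bundle.
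\end{remark}

\subsection{Products and connectedness}

\begin{thmx}\label{thm:product}
If $X$ is piecewise Hilbertian, then every product of metric $1$-currents, and every precurrent of finite rank, is a metric current. If $X$ is piecewise Euclidean, then every precurrent has finite rank, so that currents and precurrents coincide.
\end{thmx}

Let $\mathbf W_k(X)$ be the linear span of the products of $k$ normal $1$-currents.

\begin{thmx}\label{thm:density}
For any complete separable metric space $X$, the following are equivalent:
\begin{enumerate}
\item $X$ is curve rectifiable;
\item for every $k\ge1$, every $T\in\Mbf_k(X)$ of finite rank is a limit in mass of elements of $\mathbf W_k(X)$.
\end{enumerate}
If $X$ is piecewise Euclidean, they are also equivalent to:
\begin{enumerate}\setcounter{enumi}{2}
\item for every $k\ge1$, the closure of $\mathbf W_k(X)$ in mass is exactly $\Mbf_k(X)$.
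\end{enumerate}
\end{thmx}

For $k=1$, statement (2) is the density of normal currents. The equivalence of (1) and (2) is deduced from Theorem~\ref{thm:AB} by linear algebra. The substantial addition is that, in a piecewise Hilbertian space, the approximating objects and all their limits are metric currents.

\subsubsection{Examples concerning the hypotheses}

\begin{example}[Uniform convexity is not enough]\label{ex:lq}
For every $q>2$ there is a compactly supported product of two metric $1$-currents in $\ell^q$ which is not a metric current. It is constructed in Appendix~\ref{app}.
\end{example}

\begin{example}[Finite rank is needed in Theorem~\ref{thm:density}]
In the complex Hilbert space $\ell^2$, let $\mu$ be the law of $(2^{-n}e^{i\vartheta_n})_{n\ge1}$, where the angles $\vartheta_n$ are independent and uniform. Let $D_n$ be the unit speed derivative along the $n$-th circle. Rademacher's theorem on finite-dimensional tori gives $\sum_n|D_n\pi|^2\le\Lip(\pi)^2$ a.e. Hence
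\[
T(f,\pi_1,\pi_2):=\sum_{n\ge1}\int f\,(D_{2n-1}\pi_1\,D_{2n}\pi_2-D_{2n}\pi_1\,D_{2n-1}\pi_2)\,d\mu
\]
is local and alternating, and $\|T\|\le\mu$. Integration by parts on each $2$-torus gives $T(f,\pi_1,\pi_2)=-T(\pi_1,f,\pi_2)$. Since $\mu$ has compact support, this implies joint continuity. So $T\in\Mbf_2(\ell^2)$.

Put $x^n:=\operatorname{Re}x_n$. The measure $T(\cdot,x^{2n-1},x^{2n})$ has total variation $4/\pi^2$ for every $n$. For a product, the corresponding total variation tends to zero as $n\to\infty$, because $(Dx^n)_n\in\ell^2$ a.e.\ for every derivation $D$. Thus $T$ is at distance at least $4/\pi^2$ from $\mathbf W_2(\ell^2)$, although $\ell^2$ is curve rectifiable.
\end{example}

We do not decide whether products are currents in $\ell^p$ for $1\le p<2$. Nor do we characterize, for $k\ge2$, the spaces in which normal $k$-currents are dense.

\subsection{Lower semicontinuity}
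A continuous function $W:\R^{n\times k}\to\R$ is \emph{quasiconvex} if $\fint_UW(A+\nabla\varphi)\ge W(A)$ for every matrix $A$, every bounded open $U\subset\R^k$, and every $\varphi\in W_0^{1,\infty}(U;\R^n)$. Given derivations $D_1,\dots,D_k$ and a Lipschitz map $F:X\to\R^n$, we write $DF$ for the matrix with columns $D_iF$.

\begin{thmx}\label{thm:lsc}
Let $X$ be piecewise Hilbertian, and let $D_1,\dots,D_k$ be derivations relative to a measure $\mu$. If $F_m\overset*\rightharpoonup F$ in $\Lip(X;\R^n)$, then
\[
\liminf_{m\to\infty}\int\theta\,W(DF_m)\,d\mu\ge\int\theta\,W(DF)\,d\mu
\]
for every quasiconvex $W$ and every nonnegative $\theta\in L^1(\mu)$.
\end{thmx}

The proof runs as follows. After completing the $1$-currents to cycles, we construct at each scale a family of measure preserving random displacements indexed by vectors $v\in\R^k$. Each scale is obtained from the previous one by composing two displacements at an angle of $\pi/3$. This dissipates an energy, and the dissipation controls the distance of the displacements from linear ones. At most scales they therefore move points along $k$-planes, on which quasiconvexity can be applied. The errors are only square summable over the scales, so they must be made to enter quadratically. This is achieved by a weak estimate, Lemma~\ref{lem:linear}(c).

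\subsection*{Organization}
Section~\ref{sec:prelim} collects the known tools. Section~\ref{sec:steps} constructs the displacements. Theorem~\ref{thm:lsc} is proved in Section~\ref{sec:lsc}, and Theorems~\ref{thm:euclid}, \ref{thm:product} and~\ref{thm:density} are deduced in Section~\ref{sec:char}. The appendix contains Example~\ref{ex:lq}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Derivations and cycles}
By \cite[Theorem 3.5]{AK}, a derivation $D$ satisfies the Leibniz rule, and the chain rule for $C^1$ Lipschitz functions of finitely many Lipschitz functions. Moreover, $D\pi=D\pi'$ a.e.\ on $\{\pi=\pi'\}$. If $\pi^m\overset*\rightharpoonup\pi$, then $D\pi^m\to D\pi$ weakly-$*$ in $L^\infty(\mu)$. A combination of derivations with bounded Borel coefficients is again a derivation.

Let $H$ be a separable Hilbert space with orthonormal coordinates $x^l$, and let $D$ be a derivation on $H$. Testing with finite rational combinations of the $x^l$ shows that $z:=(Dx^l)_l$ is a bounded $H$-valued field. By the chain rule, $D\varphi=\dpr{\nabla\varphi,z}$ for smooth Lipschitz $\varphi$ depending on finitely many coordinates. We call such functions \emph{cylindrical}.

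\begin{lemma}[{\cite[Section 5]{AB}, \cite{BCTVW}}]\label{lem:cycle}
For every $S\in\Mbf_1(H)$ there is a cycle $\widehat S\in\Mbf_1(H\oplus\R)$ whose restriction to $H\times\{0\}$ is $S$.
\end{lemma}

We also use the superposition principle in $\R^\infty$ \cite[Theorem 7.1]{AT}, in the following stationary form. Let $\nu$ be a probability measure on a separable Hilbert space, and let $b$ be a bounded Borel vector field with $\int\dpr{\nabla\varphi,b}\,d\nu=0$ for all cylindrical $\varphi$. Then there is a random Lipschitz curve $\xi$, defined on $[0,1]$, such that $\xi'=b(\xi)$ a.e.\ and $\xi(\sigma)$ has law $\nu$ for every $\sigma$.

\subsection{Spherical averages}
Let $k\ge5$, and let $(v,v')$ be uniformly distributed among the pairs of vectors in $\R^k$ of length $t$ that form an angle $\pi/3$. If $f$ is a spherical harmonic of degree $l$, then $\E[f(v')\mid v]=\lambda_lf(v)$, where
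\[
\lambda_l=\E\Big(\tfrac12+\tfrac{\sqrt3}2\,i\,\eta_1\Big)^l
\]
and $\eta_1$ is a coordinate of a uniform unit vector of $\R^{k-1}$. These are the Funk--Hecke and Laplace formulas; see \cite{CM}. The number in brackets has modulus at most one, so
\begin{equation}\label{eq:eigen}
\lambda_0=1,\qquad\lambda_1=\frac12,\qquad|\lambda_l|\le\frac14+\frac3{4(k-1)}\le\frac7{16}\quad\text{for }l\ge2.
\end{equation}

\subsection{Quasiconvex functions}
We refer to \cite{Dac} for Morrey's theorem and for quasiconvex envelopes. Let $K_R$ be the closed ball of radius $R$ in $\R^{n\times k}$. Zhang's lemma (see \cite{Mul}) provides a constant $c=c(k,n)\ge1$ with the following property. If $u_l\in W^{1,1}_{\rm loc}(\R^k;\R^n)$ and $\int\dist(\nabla u_l,K_R)\to0$, then there are Lipschitz maps $\tilde u_l$ with $|\nabla\tilde u_l|\le cR$ and $|\{u_l\ne\tilde u_l\}|\to0$. The next lemma is a standard consequence.

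\begin{lemma}\label{lem:W}
Let $W$ be quasiconvex and let $R>0$. There are Lipschitz quasiconvex functions $W_l$ which increase to $W$ on $K_R$.
\end{lemma}

\begin{proof}
Let $W_0$ be bounded, continuous, and equal to $W$ on $K_{cR}$. Let $W_l$ be the quasiconvex envelope of $f_l:=W_0+l\dist(\cdot,K_R)$. It has linear growth and is therefore Lipschitz. The sequence is nondecreasing, and $W_l\le W$ on $K_R$.

Fix $A\in K_R$ and let $U$ be the unit cube. Choose $\varphi_l\in W_0^{1,\infty}(U;\R^n)$ with $\int_Uf_l(A+\nabla\varphi_l)\le W_l(A)+1/l$. After rescaling and repeating $\varphi_l$ periodically inside $U$, we may assume that $|\varphi_l|\le1/l$. Extend $\varphi_l$ by zero. Zhang's lemma applies to $u_l(x)=Ax+\varphi_l(x)$, and the resulting maps $\tilde u_l$ converge to $Ax$ uniformly on $U$. By Morrey's theorem,
\[
W(A)\le\liminf_l\int_UW(\nabla\tilde u_l)=\liminf_l\int_UW_0(A+\nabla\varphi_l)\le\lim_lW_l(A).\qedhere
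\]
\end{proof}

\section{Displacements at every scale: a transport construction}\label{sec:steps}

In this section, $\rho$ is a probability measure on a separable Hilbert space $H$, and $k\ge5$. We are given the derivations $D_1,\dots,D_k$ of $k$ \textbf{cycles} relative to $\rho$. Let $Z(p):\R^k\to H$ be the linear map whose columns are their vector fields.

The letter $G$ denotes either a Lipschitz map $H\to\R^n$ or the identity of $H$. In the second case we set $DG:=Z$. Linear maps on $\R^k$ carry the Hilbert--Schmidt norm. We write $\|\cdot\|$ for the $L^2$ norm of a random variable or of a function on $(H,\rho)$, and we use $\dpr{\cdot,\cdot}$ both for pointwise inner products and for the inner product of $L^2(\rho)$. Constants $C,c>0$ depend only on $k$.

\begin{definition}
A \emph{step of size $t$} is a random triple $(p,v,q)\in H\times\R^k\times H$ such that:
\begin{enumerate}
\item $p$ has law $\rho$, and $v$ is uniform on the sphere of radius $t$ and independent of $p$;
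\item $(q,-v,p)$ has the same law as $(p,v,q)$.
\end{enumerate}
\end{definition}

For a.e.\ $v$, the conditional law $\Pi_v$ of $(p,q)$ has both marginals equal to $\rho$. Let $(v,v')$ be any random pair whose two components are uniform on the sphere of radius $t$. The \emph{chain driven by $(v,v')$} is the triple $(p_0,p_1,p_2)$ defined as follows. Given $(v,v')$, the pairs $(p_0,p_1)$ and $(p_1,p_2)$ have laws $\Pi_v$ and $\Pi_{v'}$, and they are conditionally independent given $p_1$. In particular, each $p_i$ has law $\rho$ and is independent of $(v,v')$.

\subsection{The construction}
Fix $t_0>0$ and put $t_j:=3^{j/2}t_0$.

\step{Level $0$.} Let $\nu$ be the product of $\rho$ with the uniform probability on a hemisphere of radius $t_0$. Since the currents are cycles, the superposition principle applies on $H\times\R^k$ to $\nu$ and the field $(p,v)\mapsto(Z(p)v,0)$. It gives a random pair $(v,\xi)$ with $\xi'=Z(\xi)v$, such that for each $\sigma$ the point $\xi(\sigma)$ has law $\rho$ and is independent of $v$. With probability $1/2$, independently, replace this pair by $(-v,\xi(1-\cdot))$. Then $(p,v,q):=(\xi(0),v,\xi(1))$ is a step of size $t_0$. Almost surely,
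\begin{equation}\label{eq:ftc}
G(q)-G(p)=\int_0^1DG(\xi(\sigma))\,v\,d\sigma.
\end{equation}
This is clear for the identity and for cylindrical maps. Any Lipschitz $G:H\to\R^n$ is the pointwise limit of equi-Lipschitz cylindrical maps $G_l$, and then $DG_l\to DG$ weakly in $L^2(\rho)$. By Mazur's lemma we may take the convergence to be strong. Then \eqref{eq:ftc} passes to the limit.

\step{From level $j$ to level $j+1$.} Let $(v,v')$ be uniform among the pairs of length $t_j$ at angle $\pi/3$. Let $(p_0,p_1,p_2)$ be the level $j$ chain that it drives, and put $w:=v+v'$. The step of level $j+1$ is $(p_0,w,p_2)$. It has size $\sqrt3\,t_j=t_{j+1}$. It satisfies (2) because $(-v',-v)$ has the same law as $(v,v')$ and drives the reversed chain.

\medskip
Let $(p,v,q)$ be the step of level $j$, and write $a:=G(q)-G(p)$. We define the \emph{slope}, the \emph{energy} and the \emph{excess} of $G$ by
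\[
A_j(p):=\frac k{t_j^2}\E[a\otimes v\mid p],\qquad Q_j:=\frac k{t_j^2}\E|a|^2,\qquad e_j^2:=\frac k{t_j^2}\E|a-A_j(p)v|^2=Q_j-\|A_j\|^2.
\]
By \eqref{eq:ftc}, $Q_0\le\|DG\|^2$. We also set
\[
\beta_j:=e_j+e_{j+1},\qquad o_j(h):=\|h(q)-h(p)\|\quad\text{for }h\in L^2(\rho).
\]

\subsection{Dissipation of energy}

\begin{lemma}\label{lem:linear}
For every $j\ge0$:
\begin{enumerate}
\item[(a)] $Q_{j+1}\le Q_j-e_j^2/24$;
\item[(b)] $o_j(A_j)+\|A_{j+1}-A_j\|\le C\beta_j$;
\item[(c)] $|\dpr{A_{j+1}-A_j,h}|\le C\beta_j\,o_j(h)$ for every matrix field $h\in L^2(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $t=t_j$, $A=A_j$ and $A'=A_{j+1}$. In the chain that defines level $j+1$, let $a_i:=G(p_i)-G(p_{i-1})$.

(a) Let $m(p,v):=\E[a\mid p,v]$, and expand $m=\sum_lm_l$ into spherical harmonics in $v$. Then $m_1=A(p)v$ and $\sum_{l\ne1}\|m_l\|^2\le t^2e_j^2/k$. Given $(v,v',p_1)$, the increments $a_1$ and $a_2$ are independent, with means $-m(p_1,-v)$ and $m(p_1,v')$. Hence, by \eqref{eq:eigen},
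\[
\frac k{t^2}\E\dpr{a_1,a_2}=\frac k{t^2}\sum_l(-1)^{l+1}\lambda_l\|m_l\|^2\le\frac12\|A\|^2+\frac7{16}e_j^2.
\]
It follows that
\[
3Q_{j+1}=\frac k{t^2}\E|a_1+a_2|^2\le2Q_j+\|A\|^2+\frac78e_j^2=3Q_j-\frac18e_j^2.
\]

(b) The four variables
\[
a_1-A(p_0)v,\qquad a_1-A(p_1)v,\qquad a_2-A(p_1)v',\qquad a_1+a_2-A'(p_0)w
\]
have norm at most $Ct\beta_j$. For the second one this follows by reversing the step. The last three give $\|(A(p_1)-A'(p_0))w\|\le Ct\beta_j$. Given $(p_0,v,p_1)$, we have $w=\frac32v+\frac{\sqrt3}2t\eta$, where $\eta$ is a uniform unit vector orthogonal to $v$. So the conditional mean of $w\otimes w$ is at least $ct^2$ times the identity, and therefore
\begin{equation}\label{eq:mid}
\|A(p_1)-A'(p_0)\|\le C\beta_j.
\end{equation}
Together with the first two variables, this gives $\|(A(p_0)-A'(p_0))v\|\le Ct\beta_j$. Since $v$ is independent of $p_0$, we obtain $\|A-A'\|\le C\beta_j$. Then \eqref{eq:mid} bounds $o_j(A)$.

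(c) We have $\E[w\mid p_0,v,p_1]=\frac32v$ and $\E[w\mid p_1,v',p_2]=\frac32v'$. Hence
\[
\dpr{A,h}=\frac k{3t^2}\E\big[\dpr{a_1,h(p_0)w}+\dpr{a_2,h(p_1)w}\big],\qquad\dpr{A',h}=\frac k{3t^2}\E\dpr{a_1+a_2,h(p_0)w}.
\]
Subtracting, we find
\[
\dpr{A'-A,h}=\frac k{3t^2}\E\dpr{a_2,(h(p_0)-h(p_1))w}.
\]
Replacing $a_2$ by $A(p_1)v'$ changes the right-hand side by at most $Ce_j\,o_j(h)$. The matrix $N(v):=\frac k{3t^2}\E[v'\otimes w\mid v]$ is bounded by $C$ and is even in $v$. By reversibility, the remaining term equals
\[
\E\dpr{A(p_1)N(v),h(p_0)-h(p_1)}=-\tfrac12\E\dpr{(A(p_1)-A(p_0))N(v),h(p_1)-h(p_0)}.
\]
This is at most $Co_j(A)\,o_j(h)$ in absolute value, and (b) concludes the proof.
\end{proof}

Little energy is dissipated below a small scale, however many levels lie beneath that scale.

\begin{lemma}\label{lem:small}
There is a nondecreasing function $\omega_G$, independent of $t_0$, with $\omega_G(t)\to0$ as $t\to0$, such that
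\[
\|DG-A_j\|^2+\big(\|DG\|^2-Q_j\big)\le\omega_G(t_j)\qquad\text{for all }j\ge0.
\]
In particular, $\sum_{i<j}e_i^2\le24\,\omega_G(t_j)$.
\end{lemma}

\begin{proof}
Let $Y$ be a bounded Lipschitz matrix field on $H$. Lemma~\ref{lem:linear}(a), applied to the identity, gives $o_i(Y)\le t_i\Lip(Y)\|Z\|$. Applied to $G$, it gives $\|A_i\|\le\|DG\|$ and $\beta_i\le2\|DG\|$. Summing Lemma~\ref{lem:linear}(c) over $i<j$, we obtain
\[
|\dpr{A_j-A_0,Y}|\le Ct_j\Lip(Y)\|Z\|\|DG\|.
\]
The same bound holds for $\dpr{A_0-DG,Y}$. Indeed, $\|\xi(\sigma)-\xi(0)\|\le t_0\|Z\|$, and by \eqref{eq:ftc},
\[
\dpr{A_0-DG,Y}=\frac k{t_0^2}\int_0^1\E\dpr{DG(\xi(\sigma))v,\,(Y(\xi(0))-Y(\xi(\sigma)))v}\,d\sigma.
\]
Since $Q_j\ge\|A_j\|^2$, the left-hand side in the statement is at most
\[
2\dpr{DG-A_j,DG}\le C\|DG\|\big(\|DG-Y\|+t_j\Lip(Y)\|Z\|\big).
\]
Define $\omega_G(t_j)$ by taking the infimum over $Y$, and likewise for any $t>0$. It tends to zero with $t$, because bounded Lipschitz fields are dense in $L^2(\rho)$. The last assertion follows from Lemma~\ref{lem:linear}(a) and $Q_0\le\|DG\|^2$.
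\end{proof}

\section{Proof of the lower semicontinuity theorem}\label{sec:lsc}

Until the end of Section~\ref{sec:cycles} we keep the setting of Section~\ref{sec:steps}. We assume that $W:\R^{n\times k}\to\R$ is quasiconvex, smooth and Lipschitz, and that $\nabla W$ is $1$-Lipschitz.

Let $F:H\to\R^n$ be $L$-Lipschitz. We keep the symbols $A_j,\beta_j$ for $G=F$, and we write $B_j,\alpha_j$ for the corresponding objects when $G=\id$. Constants $C$ may now depend on $k$, $n$, $L$ and a bound for the derivations $D_i$. The ball of radius $r$ centered at $0\in\R^k$ is denoted by $U_r$.

\subsection{Comparison of two scales}
Fix levels $j<s$ with $J:=s-j\ge2$, and set
\[
\Delta:=A_j-A_s,\qquad\alpha:=\sum_{i=j}^s\alpha_i,\qquad\zeta:=\beta_s+3^{J/2}\alpha,\qquad\Xi:=\sum_{i=j}^{s-1}\beta_i\Big(\frac{t_i}{t_s}\beta_s+\alpha\Big).
\]

\begin{lemma}\label{lem:band}
For every $\lambda\in(0,1)$, with $C$ independent of $J$ and $\lambda$,
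\begin{align}
\|\Delta\|^2&\le2\big(\|A_j\|^2-\|A_s\|^2\big)+C(\zeta^2+\Xi),\label{eq:band1}\\
\int W(A_j)\,d\rho-\int W(A_s)\,d\rho&\ge-C\lambda\|\Delta\|^2-C\lambda^{-2}(\zeta^2+\Xi).\label{eq:band2}
\end{align}
\end{lemma}

\begin{proof}
Write $t=t_s$ and $B=B_s$. By Lemma~\ref{lem:linear}(b),
\begin{equation}\label{eq:B}
\|B_i-B\|+o_i(B)\le C\alpha\qquad\text{for }j\le i\le s.
\end{equation}
For $p\in H$, we restrict $F$ to the plane through $p$ determined by $B(p)$, and subtract its expected affine part:
\[
\psi_p(z):=F(p+B(p)z)-F(p)-A_s(p)z,\qquad z\in\R^k.
\]
Each $\psi_p$ is Lipschitz.

\step{Step 1. The restriction is almost affine.}
Let $(p,p',q)$ be the level $s$ chain driven by \emph{independent} vectors $v,v'$, and put $z:=v+v'$. The definition of the excess and Lemma~\ref{lem:linear}(b) give
\begin{equation}\label{eq:chain}
\begin{aligned}
t^{-1}\|q-p-B(p)z\|+\|B(q)-B(p)\|&\le C\alpha_s,\\
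t^{-1}\|F(q)-F(p)-A_s(p)z\|+\|A_s(q)-A_s(p)\|&\le C\beta_s.
\end{aligned}
\end{equation}
Since $F$ is Lipschitz, it follows that $\|\psi_p(z)\|\le Ct(\beta_s+\alpha_s)$. The vector $z$ is independent of $p$. Its density is proportional to $|z|^{-1}(4t^2-|z|^2)^{(k-3)/2}$ on $U_{2t}$, and hence is at least $ct^{-k}$ on $U_{3t/2}$. Therefore
\begin{equation}\label{eq:M}
M(p):=\frac1t\Big(\fint_{U_{3t/2}}|\psi_p|^2\Big)^{1/2}\qquad\text{satisfies}\qquad\|M\|\le C(\beta_s+\alpha_s).
\end{equation}

\step{Step 2. The linear term.}
Let $\eta_t$ be a standard mollifier supported in $U_{t/2}$. For $x\in H$ and a linear map $P:\R^k\to H$, let $\Gamma(x,P)$ be the gradient at $0$ of the convolution of $z\mapsto F(x+Pz)$ with $\eta_t$. Placing the derivative on $\eta_t$ gives
\[
|\Gamma(x,P)-\Gamma(x',P')|\le C\big(t^{-1}|x-x'|+|P-P'|\big).
\]
For $|y|\le t$ we also have
\begin{gather*}
\Gamma(p+B(p)y,B(p))=A_s(p)+\nabla(\psi_p*\eta_t)(y),\\
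|\nabla(\psi_p*\eta_t)(y)|+t\,|\nabla^2(\psi_p*\eta_t)(y)|\le CM(p).
\end{gather*}
Set $\bar A(p):=\Gamma(p,B(p))$. Taking $y=0$ gives $\|\bar A-A_s\|\le C\zeta$. If $(p,v,q)$ is the step of level $i$, with $j\le i<s$, then taking $y=v$ gives
\[
|\bar A(q)-\bar A(p)|\le C\Big(\frac{t_i}tM(p)+\frac{|q-p-B(p)v|}t+|B(q)-B(p)|\Big).
\]
By \eqref{eq:B} and \eqref{eq:M}, this yields $o_i(\bar A)\le C(t_i\beta_s/t+\alpha)$.

Let $\Theta$ be any $1$-Lipschitz map of $\R^{n\times k}$ into itself. Apply Lemma~\ref{lem:linear}(c) with $h=\Theta(\bar A)$ and sum over $j\le i<s$. This gives $|\dpr{\Theta(\bar A),\Delta}|\le C\Xi$, and hence
\begin{equation}\label{eq:lin}
|\dpr{\Theta(A_s),\Delta}|\le C\Xi+C\zeta\|\Delta\|.
\end{equation}
We have $\|A_j\|^2-\|A_s\|^2=\|\Delta\|^2+2\dpr{A_s,\Delta}$. So \eqref{eq:lin} with $\Theta=\id$, together with Young's inequality, proves \eqref{eq:band1}.

\step{Step 3. The field $\Delta$ is almost a gradient along the plane.}
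Return to the chain of Step 1. Multiply its law by a function of $z$, bounded by $C$, so that $z$ becomes uniform on $U_t$. For the rest of the proof we use this new law. The estimates \eqref{eq:chain} persist, and given $z$, both $p$ and $q$ still have law $\rho$.

Let $\Psi_p(z)$ be the average of $\psi_p$ over $z+U_{t_j}$; note that $t_j\le t/3$. We claim that
\begin{equation}\label{eq:grad}
\|\Delta(q)-\nabla\Psi_p(z)\|\le C\zeta.
\end{equation}
Define $\Gamma'(x,P):=kt_j^{-2}\,\E[F(x+Pu)\otimes u]$, where $u$ is uniform on the sphere of radius $t_j$. Then
\[
|\Gamma'(x,P)-\Gamma'(x',P')|\le C\big(t_j^{-1}|x-x'|+|P-P'|\big).
\]
The definitions of $A_j$ and of the excess of the identity give $\|A_j-\Gamma'(\cdot,B_j(\cdot))\|\le C\alpha_j$. The divergence theorem gives
\[
\Gamma'(p+B(p)z,B(p))=A_s(p)+\nabla\Psi_p(z).
\]
Compare this with $\Gamma'(q,B_j(q))$, using \eqref{eq:B} and \eqref{eq:chain}. We obtain
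\[
\|A_j(q)-A_s(p)-\nabla\Psi_p(z)\|\le C(t/t_j)\,\alpha=C\,3^{J/2}\alpha.
\]
Since $\|A_s(q)-A_s(p)\|\le C\beta_s$, the claim follows.

\step{Step 4. The quadratic term.}
Let $R(A,P):=W(A+P)-W(A)-\dpr{\nabla W(A),P}$. Then $|R(A,P)|\le|P|^2$, and
\[
|R(A,P)-R(A',P')|\le2\big(|A-A'|+|P-P'|\big)\big(|P|+|P'|\big).
\]
Since $q$ has law $\rho$, estimates \eqref{eq:chain} and \eqref{eq:grad} imply
\begin{equation}\label{eq:R}
\int R(A_s,\Delta)\,d\rho\ge\int\fint_{U_t}R\big(A_s(p),\nabla\Psi_p(z)\big)\,dz\,d\rho(p)-C\zeta(\|\Delta\|+\zeta).
\end{equation}
Let $\chi:U_t\to[0,1]$ be equal to $1$ on $U_{(1-\lambda)t}$ and to $0$ on $\partial U_t$, with $|\nabla\chi|\le1/(\lambda t)$. Put $\Sigma:=U_t\setminus U_{(1-\lambda)t}$. Quasiconvexity gives $\int_{U_t}R(A_s(p),\nabla(\chi\Psi_p))\ge0$. Moreover, $\fint_{U_t}|\Psi_p|^2\le Ct^2M(p)^2$. Hence
\[
\fint_{U_t}R(A_s(p),\nabla\Psi_p)\ge-C\fint_{U_t}\mathbf 1_\Sigma|\nabla\Psi_p|^2-C\lambda^{-2}M(p)^2.
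\]
Now $q$ is independent of $z$, and $z\in\Sigma$ with probability at most $k\lambda$. So \eqref{eq:grad} gives
\[
\E\big[\mathbf 1_\Sigma(z)|\nabla\Psi_p(z)|^2\big]\le2k\lambda\|\Delta\|^2+C\zeta^2.
\]
The left-hand side of \eqref{eq:band2} equals $\int R(A_s,\Delta)\,d\rho+\dpr{\nabla W(A_s),\Delta}$. We conclude from \eqref{eq:R}, the last two displays, \eqref{eq:M}, estimate \eqref{eq:lin} with $\Theta=\nabla W$, and the inequality $\zeta\|\Delta\|\le\lambda\|\Delta\|^2+\lambda^{-1}\zeta^2$.
\end{proof}

\subsection{The theorem for cycles}\label{sec:cycles}

\begin{proposition}\label{prop:cycles}
If the maps $F_m:H\to\R^n$ are $L$-Lipschitz and converge uniformly to $F$, then $\liminf_m\int W(DF_m)\,d\rho\ge\int W(DF)\,d\rho$.
\end{proposition}

\begin{proof}
\emph{Step 1. Summation over the scales.}
Consider first a single $L$-Lipschitz map. Fix $\lambda\in(0,1)$ and integers $J\ge2$ and $N\ge1$. By Lemmas~\ref{lem:linear}(a) and~\ref{lem:small},
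\[
\sum_{i\ge0}\beta_i^2\le C,\qquad\varepsilon^2:=\sum_{i<(N+1)J}\alpha_i^2\le C\min\big\{1,\omega_{\id}(t_{(N+1)J+1})\big\}.
\]
For $J\le s<(N+1)J$, let $\zeta_s$ and $\Xi_s$ be the quantities of Lemma~\ref{lem:band} for the pair $(s-J,s)$. Since $t_i/t_s=3^{(i-s)/2}$, we have
\[
\sum_s\sum_{i<s}\frac{t_i}{t_s}\beta_i\beta_s\le C\sum_i\beta_i^2.
\]
The terms containing $\alpha$ are bounded by the Cauchy--Schwarz inequality. Altogether,
\[
\sum_s(\zeta_s^2+\Xi_s)\le C+C_J\varepsilon,
\]
where $C$ is independent of $J$, and neither constant depends on $N$ or $t_0$.

Now sum \eqref{eq:band1} and \eqref{eq:band2} over $s$ and divide by $J$. The differences $\|A_{s-J}\|^2-\|A_s\|^2$ and $\int W(A_{s-J})-\int W(A_s)$ telescope in each residue class modulo $J$. Since $\|A_r\|\le C$, we obtain
\begin{equation}\label{eq:sum}
\frac1J\sum_{r=0}^{J-1}\Big(\int W(A_r)\,d\rho-\int W(A_{r+NJ})\,d\rho\Big)\ge-C\lambda-C\lambda^{-2}\Big(\frac1J+C_J\varepsilon\Big).
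\end{equation}

\step{Step 2. The two extreme scales.}
Fix also $\delta>0$. For each $m$, perform the construction with $t_0=3^{-NJ/2}\delta$. Here $N=N(m)$ is chosen so large that $\omega_{F_m}(t_J)\le1/m$. Write $A_i^m$ for the slopes of $F_m$, and let $0\le r<J$. By Lemma~\ref{lem:small},
\[
\|A_r^m-DF_m\|^2\le1/m.
\]
The scales $t_{r+NJ}$ and $t_{(N+1)J+1}$ lie in $[\delta,3^J\delta]$. The slope is linear in the map, so Lemma~\ref{lem:small}, applied to $F$, gives
\[
\|A^m_{r+NJ}-DF\|\le C\delta^{-1}\sup|F_m-F|+\omega_F(3^J\delta)^{1/2}.
\]
Apply \eqref{eq:sum} to $F_m$ and let $m\to\infty$. We find that
\begin{multline*}
\liminf_m\int W(DF_m)\,d\rho-\int W(DF)\,d\rho\\
\ge-\Lip(W)\,\omega_F(3^J\delta)^{1/2}-C\lambda-C\lambda^{-2}\Big(\frac1J+C_J\,\omega_{\id}(3^J\delta)^{1/2}\Big).
\end{multline*}
Finally, let $\delta\to0$, then $J\to\infty$, and then $\lambda\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsc}}

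\step{Step 1. The integrand.}
If $k<5$, add zero derivations and regard $W$ as a function of the first $k$ columns. It remains quasiconvex by Fubini's theorem.

The matrices $DF_m$ and $DF$ take values in a fixed ball $K_R$. By Lemma~\ref{lem:W} and monotone convergence, we may assume that $W$ is Lipschitz. Mollification preserves quasiconvexity, approximates $W$ uniformly, and makes its Hessian bounded. After multiplying by a positive constant, we may therefore assume that $W$ is as at the start of this section.

\step{Step 2. Reduction to Hilbert space.}
The functions $W(DF_m)$ are uniformly bounded. Moreover, $\theta$ is an $L^1$ limit of finite positive combinations of indicators of compact sets that embed bi-Lipschitzly into $H=\ell^2$. So it suffices to treat $\theta=\mathbf 1_K$, where $K$ is compact and $\iota:K\to H$ is a bi-Lipschitz embedding.

On $K$, weak-$*$ convergence implies uniform convergence. McShane's formula, used with a common Lipschitz constant, extends uniformly convergent equi-Lipschitz sequences from a subset to sequences of the same kind on the whole space. For $\pi\in\Lip(H)$, define $D_i'\pi$ by $(D_i'\pi)\circ\iota=D_i\tilde\pi$ on $K$, where $\tilde\pi$ is any Lipschitz extension of $\pi\circ\iota$ to $X$. By locality this does not depend on the extension. By the preceding remark, $D_i'$ is a derivation relative to $\iota_\#(\mu\mres K)$. We also extend the components of $F_m\circ\iota^{-1}$ and $F\circ\iota^{-1}$ to $H$ by McShane's formula.

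We may thus assume that $X=H$, that $\theta=1$, that $\mu\ne0$, and that $F_m\to F$ uniformly.

\step{Step 3. Completion to cycles.}
Let $S_i$ be the $1$-current of $D_i$, and let $\widehat S_i$ be the cycle given by Lemma~\ref{lem:cycle}. Denote the last coordinate of $H\oplus\R$ by $y$, and set
\[
\rho:=\mu+\sum_i\|\widehat S_i\|\mres\{y\ne0\}.
\]
The derivations of the $\widehat S_i$ relative to $\rho$ agree with the $D_i$ on $\{y=0\}$, and we denote them by the same symbols. Dividing $\rho$ and the cycles by a common constant, we may assume that $\rho$ is a probability measure.

Extend $F_m$ and $F$ so that they do not depend on $y$. For $\kappa>0$, put $\chi:=(1-|y|/\kappa)_+$ and $G_m:=F+\chi(F_m-F)$. These maps are equi-Lipschitz and converge uniformly to $F$. By the Leibniz rule,
\[
DG_m-DF-\chi(DF_m-DF)\longrightarrow0\qquad\text{in }L^\infty(\rho).
\]
Apply Proposition~\ref{prop:cycles} to $(G_m)$, and cancel the contribution of $\{|y|\ge\kappa\}$ from both sides. This gives
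\[
\liminf_m\int W(DF_m)\,d\mu\ge\int W(DF)\,d\mu-C\Lip(W)\,\rho(\{0<|y|<\kappa\}),
\]
with $C$ independent of $\kappa$. Letting $\kappa\to0$ completes the proof.\qed

\section{Proof of the characterizations}\label{sec:char}

\begin{lemma}\label{lem:rank}
Every precurrent of finite rank is a limit in mass of finite sums of products of metric $1$-currents.
\end{lemma}

\begin{proof}
Let $T$ be such a precurrent, let $\mu=\|T\|$, and let $\tau(\pi_1,\dots,\pi_k)\in L^\infty(\mu)$ be the density of the measure $T(\cdot,\pi_1,\dots,\pi_k)$. By exhaustion, it suffices to show that every Borel set $E$ of positive measure contains a Borel set $E'$ of positive measure for which $T\mres E'$ is a finite sum of products. We may assume that the rank of $T$ is bounded on $E$.

Let $s\ge0$ be maximal with the following property: there are contractions $D_1,\dots,D_s$ and Lipschitz functions $g_1,\dots,g_s$ such that the matrix $P=(D_ag_b)$ is invertible on a subset of $E$ of positive measure. Choose $E'\subset E$ of positive measure on which $P^{-1}$ exists and is bounded. Define derivations
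\[
D'_b:=\mathbf 1_{E'}\sum_a(P^{-1})_{ba}D_a.
\]
Given a contraction $D$ and a Lipschitz function $\pi$, border $P$ with the row of $D$ and the column of $\pi$. By maximality, the resulting matrix is singular a.e.\ on $E$. This means that $D\pi=\sum_b(Dg_b)\,D'_b\pi$ a.e.\ on $E'$. In other words,
\[
\tau(\pi_1,\pi_2,\dots,\pi_k)=\sum_b(D'_b\pi_1)\,\tau(g_b,\pi_2,\dots,\pi_k)\qquad\text{a.e.\ on }E'.
\]
Since $\tau$ is alternating, the same expansion holds in each variable. Applying it $k$ times, we get
\[
\tau(\pi_1,\dots,\pi_k)=\sum_{b_1<\dots<b_k}\tau(g_{b_1},\dots,g_{b_k})\det(D'_{b_i}\pi_j)\qquad\text{a.e.\ on }E'.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:product}}
Let $X$ be piecewise Hilbertian. A product is local and has finite mass, so only joint continuity has to be checked. Both $\det$ and $-\det$ are quasiconvex on $\R^{k\times k}$. Apply Theorem~\ref{thm:lsc} to these two integrands, with $F_m=(\pi_1^m,\dots,\pi_k^m)$ and with the weights $(f\theta)_+$ and $(f\theta)_-$. This gives
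\[
\int f\theta\det(D_i\pi_j^m)\,d\mu\longrightarrow\int f\theta\det(D_i\pi_j)\,d\mu.
\]
Hence products are metric currents. By Lemma~\ref{lem:rank}, so are precurrents of finite rank.

Next, let $E\subset X$ be a Borel set with a bi-Lipschitz embedding $\iota$ into $\R^d$, and extend $\iota$ to a Lipschitz map on $X$. Every $\pi\in\Lip(X)$ agrees on $E$ with $\varphi\circ\iota$ for some $\varphi\in\Lip(\R^d)$. For any derivations $D_1,\dots,D_{d+1}$ and smooth Lipschitz $\varphi_1,\dots,\varphi_{d+1}$, the chain rule shows that $\det(D_i(\varphi_j\circ\iota))=0$ a.e. This determinant is weak-$*$ continuous in each $\varphi_j$ separately. Approximating the $\varphi_j$ one at a time, we see that it vanishes for all Lipschitz $\varphi_j$. Thus every precurrent has rank at most $d$ on $E$.\qed

\subsection{Proof of Theorem~\ref{thm:euclid}}
Assume (1). The measures in (2) are induced, up to sign, by contractions of the metric current. So they are flat by \eqref{eq:one}.

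Assume (2). By \eqref{eq:one}, the vectors $\tau(x)\mres dx_I$ belong to $V(\mu,x)$ for a.e.\ $x$. A $k$-vector lies in the $k$-th exterior power of the span of its contractions, and (3) follows.

Assume (3). Choose Borel fields $v_1,\dots,v_d$ whose nonzero values at $x$ form an orthonormal basis of $V(\mu,x)$. Then
\[
\tau=\sum_{i_1<\dots<i_k}\theta_{i_1\dots i_k}\,v_{i_1}\wedge\dots\wedge v_{i_k},\qquad\theta_{i_1\dots i_k}\in L^1(\mu).
\]
By \eqref{eq:one}, each $v_i\mu$ is induced by a metric $1$-current, whose derivation acts on smooth functions as $\dpr{\nabla\,\cdot\,,v_i}$. The corresponding sum of products is a metric $k$-current by Theorem~\ref{thm:product}, and it induces $\tau\mu$.\qed

\subsection{Proof of Theorem~\ref{thm:density}}
Assume (1). By Lemma~\ref{lem:rank}, it suffices to approximate a single product, with data $\mu$, $\theta$ and $S_1,\dots,S_k$. After restricting the $S_i$, we may assume that $\|S_i\|\le C\mu$. For $\delta\in(0,1)$, Theorem~\ref{thm:AB} provides normal currents $N_i$ with $\Mbf(S_i-N_i)\le\delta^2$. By the Lebesgue decomposition and Chebyshev's inequality, there is a Borel set $E$ such that
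\[
\mu(X\setminus E)\le k\delta,\qquad\|S_i-N_i\|\mres E\le\delta\,\mu\mres E\quad\text{for all }i.
\]
Consider the product of $N_1,\dots,N_k$ relative to $\mu\mres E$, with coefficient $\theta$. Its distance in mass from the given product is at most $C'\delta\|\theta\|_{L^1(\mu)}+C'\int_{X\setminus E}|\theta|\,d\mu$, with $C'$ independent of $\delta$. This tends to zero with $\delta$, which proves (2).

Assume (2), and take $k=1$. A product of one normal current $N$ has the form $N\mres g$ with $g\in L^1(\|N\|)$. It is the limit in mass of the normal currents $N\mres g_l$, where the $g_l$ are bounded Lipschitz functions converging to $g$ in $L^1(\|N\|)$. Since every $1$-current has finite rank, normal currents are dense in $\Mbf_1(X)$. Then (1) follows from Theorem~\ref{thm:AB}.

Finally, let $X$ be piecewise Euclidean. By Theorem~\ref{thm:product}, every current has finite rank, and $\mathbf W_k(X)$ is contained in the closed space $\Mbf_k(X)$. Hence (2) and (3) are equivalent.\qed

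\appendix
\section{A product in $\ell^q$ which is not a current}\label{app}

Fix $q>2$. We map the Heisenberg group into $\ell^q$ using amplitudes that are $q$-summable but not square summable.

\step{Step 1. The currents.}
On $\R^3$, let $Z_1=\partial_x$ and $Z_2=\partial_y+x\partial_z$. Both fields preserve Lebesgue measure. Choose a real function $g\in C_c^\infty((0,1))$ which is positive on $[1/4,3/4]$, and set
\[
u(x,y,z):=e^{2\pi iz}\sum_{l\in\mathbb Z}e^{2\pi ily}g(x+l).
\]
Let $\tilde u$ be defined in the same way from $g(\cdot+1/2)$, and let $U:=(u,\tilde u)$. At each point, at most one term of each sum is nonzero. The fields $Z_1$ and $Z_2$ act on such sums by replacing $g(s)$ with $g'(s)$ and $2\pi is\,g(s)$, respectively. Hence $|U|\ge c>0$, and $U$ is bounded together with its derivatives of order at most two along $Z_1,Z_2$. For $j\ge0$, define
\[
U_j=(u_j,\tilde u_j):=2^{-j}U(2^jx,2^jy,4^jz),\qquad b_j:=(j+1)^{-1/2}.
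\]
Then $|U_j|$ is comparable to $2^{-j}$, while $|Z_aU_j|\le C$ and $|Z_aZ_bU_j|\le C2^j$.

Since $\sum_jb_j^q<\infty$, the map $\Phi:=(x,y,(b_jU_j)_{j\ge0})$ into $\ell^q$ is continuous, and it is Lipschitz along the integral curves of constant combinations of $Z_1,Z_2$. It is injective on $\Omega:=[0,1]^2\times[0,1)$. Put $\mu:=\Phi_\#(\mathcal L^3\mres\Omega)$. The functionals
\[
S_a(f,\pi):=\int_\Omega f(\Phi)\,Z_a(\pi\circ\Phi),\qquad a=1,2,
\]
are superpositions of Lipschitz curves. So they are metric $1$-currents, with $\|S_a\|\le C\mu$. Identify $(\pi_1,\pi_2)$ with $\pi=\pi_1+i\pi_2$. The product $T$ of $S_1,S_2$ with $\theta=1$ satisfies
\[
T(1,\pi_1,\pi_2)=\int_\Omega\mathcal J(\pi\circ\Phi),\qquad\mathcal J(F):=\operatorname{Im}\big(\overline{Z_1F}\,Z_2F\big).
\]

\step{Step 2. The test functions.}
For $m\ge1$, let
\[
F_m:=\sum_{m\le j<2m}b_ju_j,\qquad\sigma_m:=\max_{m\le l<2m}\ \sum_{a=1}^2\Big|\sum_{j=m}^lb_jZ_au_j\Big|.
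\]
Note that $\frac12\le\sum_{m\le j<2m}b_j^2\le1$. For fixed $(x,y)$, the inner sums are partial sums of a lacunary series in $z$ with coefficients $O(b_j)$. The maximal inequality for lacunary series \cite[Chapter V, \S8]{Zyg} gives $\int_\Omega\sigma_m^4\le C$. By orthogonality in $z$,
\begin{equation}\label{eq:jac}
\int_\Omega\mathcal J(F_m)=\sum_{m\le j<2m}b_j^2\int_0^12\pi s\,g(s)g'(s)\,ds\le-\frac\pi2\int_0^1g^2.
\end{equation}

We claim that, for $\xi,\xi'\in\Omega$,
\begin{equation}\label{eq:lip}
|F_m(\xi)-F_m(\xi')|\le C(1+\sigma_m(\xi))\,|\Phi(\xi)-\Phi(\xi')|_q.
\end{equation}
Let $r$ be the distance between the $(x,y)$ components of $\xi$ and $\xi'$, so that $r\le C|\Phi(\xi)-\Phi(\xi')|_q$. Follow a constant combination of $Z_1,Z_2$ from $\xi$ to a point $\xi''$ with the same $(x,y)$ component as $\xi'$. Then $|\Phi(\xi)-\Phi(\xi'')|_q\le Cr$. Use Taylor's formula for the terms of $F_m$ with $2^jr\le1$, and the bound $|u_j|\le C2^{-j}$ for the others. This gives $|F_m(\xi)-F_m(\xi'')|\le C(1+\sigma_m(\xi))r$.

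It remains to show that $|F_m(\xi')-F_m(\xi'')|\le C|\Phi(\xi')-\Phi(\xi'')|_q$. By periodicity in $z$, we may assume that $\xi'-\xi''=(0,0,h)$ with $0<|h|\le1/2$. Then
\[
U_j(\xi')-U_j(\xi'')=(e^{2\pi i4^jh}-1)\,U_j(\xi'').
\]
Let $l\ge0$ be the largest integer with $4^l|h|\le1/2$. The $l$-th component of $\Phi$ gives $|\Phi(\xi')-\Phi(\xi'')|_q\ge cb_l2^{-l}$. On the other hand,
\[
|F_m(\xi')-F_m(\xi'')|\le C\sum_{j\ge0}b_j2^{-j}\min\{1,4^{j-l}\}\le Cb_l2^{-l}.
\]
This proves \eqref{eq:lip}.

\step{Step 3. Failure of joint continuity.}
Let $\Lambda\ge1$ and $E_m:=\Omega\cap\{\sigma_m\le\Lambda\}$. By \eqref{eq:lip}, McShane's theorem and truncation, there is $\pi^m:\ell^q\to\mathbb C$ such that
\[
\pi^m\circ\Phi=F_m\ \text{ on }E_m,\qquad\Lip(\pi^m)\le C\Lambda,\qquad|\pi^m|\le C2^{-m}.
\]
The derivatives of $\pi^m\circ\Phi$ and $F_m$ along $Z_1,Z_2$ agree a.e.\ on $E_m$. Therefore
\[
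\Big|T(1,\pi_1^m,\pi_2^m)-\int_\Omega\mathcal J(F_m)\Big|\le C\int_{\Omega\setminus E_m}(\sigma_m^2+\Lambda^2)\le C\Lambda^{-2}\int_\Omega\sigma_m^4\le C\Lambda^{-2}.
\]
For a large fixed $\Lambda$, estimate \eqref{eq:jac} shows that $T(1,\pi_1^m,\pi_2^m)$ stays away from zero, although $\pi^m\overset*\rightharpoonup0$. Hence $T$ is not a metric current.\qed

\end{document}
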